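# The optimal rate of convergence of the uniform spanning tree Peano curve to SLE₈

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the uniform spanning tree on $\delta\mathbb Z^2$ with its scaling limit so that, outside an event of probability smaller than any prescribed power of $\delta$, the Peano curve is within uniform distance $\delta^{1-\epsilon}$ of SLE$_8$, up to reparametrization. On the same event, all branches of the tree are simultaneously within $\delta^{1-\epsilon}$ of the continuum branches. The exponent $1$ cannot be improved. The proof deforms the lattice into a finer one and uses the stress tensor of the tree to realize this deformation by local moves that preserve connectivity.

## 1. Introduction

The Schramm–Loewner evolution (SLE) [S1] is the scaling limit of curves in several planar lattice models, among them loop-erased random walk and the uniform spanning tree [LSW]. In [S2], Schramm asked for estimates of the speed of these convergences. Good estimates would allow SLE to be used on scales much smaller than the size of the system. The model for such a result is the theorem of Komlós, Major and Tusnády [KMT], which keeps a random walk close to a Brownian motion almost down to the lattice scale.

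The published estimates are far from this. For loop-erased random walk with mesh $\delta$, Beneš, Johansson Viklund and Kozdron [BJK] obtained the rate $\delta^{1/24-\epsilon}$ for the Loewner driving function and a logarithmic rate for the path. Johansson Viklund [JV] deduced the rate $\delta^{1/984-\epsilon}$ for the path in smooth domains. Power rates have since been obtained for other models; see [BR] and [LMZ]. These proofs pass from a martingale observable to the driving function and then to the curve, and each step loses a power. We know of no published rate for the Peano curve of the spanning tree, and of no published sharp exponent for any lattice curve converging to SLE.

In this paper we determine the exponent for the Peano curve and for the entire tree. We work in the whole plane and with curves modulo reparametrization, whereas [BJK] and [JV] work in domains with the capacity parametrization.

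### 1.1. The main result and a plan of the paper

Let $\eta_\delta$ be the Peano curve of the uniform spanning tree on $\delta\mathbb Z^2$. It runs from $\infty$ to $\infty$ midway between the tree and its dual, with the tree on its left. Give the Riemann sphere the chordal metric. For two curves, let $d$ be their uniform distance, minimized over increasing reparametrizations.

Following [S1], let $\mathfrak T_\delta$ be the closure of the set of triples $(x,y,\gamma_{xy})$, where $x,y$ are vertices and $\gamma_{xy}$ is the tree path between them, viewed as a compact set. Let $d_{\mathcal H}$ be the Hausdorff distance between such sets of triples.

It is known that $\mathfrak T_\delta$ converges in law to the continuum tree $\mathfrak T$. It is also known that $\eta_\delta$, parametrized by area, converges in law locally uniformly to whole-plane space-filling SLE$_8$, which we denote by $\eta$. See [LSW] and [HS, Theorem 1.1 and Section 3].

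**Theorem 1.1.** *Let $\epsilon,\nu>0$. For every sufficiently small $\delta$ there is a coupling of the uniform spanning tree on $\delta\mathbb Z^2$ with $\eta$ and $\mathfrak T$ such that*
$$
\mathbb P\Big(d(\eta_\delta,\eta)+d_{\mathcal H}(\mathfrak T_\delta,\mathfrak T)>\delta^{1-\epsilon}\Big)\le\delta^{\nu}.
$$
*In every coupling, $d(\eta_\delta,\eta)\ge c\delta$ for a universal $c>0$. In particular, the Prokhorov distance between the laws of $\eta_\delta$ and $\eta$ is $\delta^{1+o(1)}$.*

In lattice units, the Peano curve follows SLE$_8$ to within $n^\epsilon$ throughout a ball of radius $n$.

We join $\mathbb Z^2$ to the finer lattice $\frac{1+i}2\mathbb Z^2$ by a family of planar networks, introduced in Section 2. The proof then has four parts.

In Section 3 we estimate the conditional expectation of a local observable, given the tree outside a block and the connections made inside it. In Section 4 we show that the derivative of the measure along the family is locally a product of the stress tensor with another observable. In Section 5 we use holomorphicity of the stress tensor to turn this identity into a continuity equation. In Section 6 we solve that equation by a Markov chain whose moves preserve connectivity, and we sum over meshes. Section 7 discusses the rate, and Appendix A contains a crossing estimate.

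Several ideas come from earlier work. Comparing a lattice with a finer one to obtain a Cauchy sequence is Kozma's strategy [Ko]. Transport by local moves that preserve connectivity is used in [DKKMO], where the moves are exact star–triangle transformations. Section 3 is a quantitative use of the discovery of Kenyon and Wilson [KW] that planar connection probabilities are determined by electrical data. For the fermionic description of the tree and for lattice local fields, see [Ka], [CCRR], [HKV] and [AR]. That the leading lattice correction is quadratic in the stress tensor is a prediction of conformal field theory [Ca]. What we add is a way to convert such a correction into a coupling.

## 2. Notation and preliminaries

### 2.1. A family of networks

Let $\mathbb U$ be the planar graph whose vertices are the points of $\mathbb Z^2$ and the *centres* of its faces. Its edges are the *sides*, that is, the edges of $\mathbb Z^2$, and the *spokes* joining each centre to its four corners. For $0<t<1$, give the sides conductance $c_e=1-t$ and the spokes conductance $c_e=t$. The spokes alone form the lattice $\frac{1+i}2\mathbb Z^2$.

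For an integer $r$, we write $\Lambda_r$ for the square $[-r,r]^2$ and for the subgraph it contains. Translation by $x\in\mathbb Z^2$ is $\tau_x$, and $F_x=\tau_xF$. **All constants are independent of $t$.** We call an object *bounded* if its coefficients and the radius of its support are bounded by such constants.

Let $\Delta u(x)=\sum_y c_{xy}(u(x)-u(y))$. A function is harmonic at a centre when its value there is the average over the four corners. We always extend functions on $\mathbb Z^2$ to $\mathbb U$ in this way. The resulting operator on $\mathbb Z^2$ has Fourier symbol
$$
P(p)=\omega_1^2+\omega_2^2-\tfrac t4\omega_1^2\omega_2^2\ \ge\ \tfrac12(\omega_1^2+\omega_2^2),\qquad \omega_a=2\sin(p_a/2).
$$

For $x,y\in\mathbb Z^2$, put
$$
G(x,y)=(2\pi)^{-2}\int_{[-\pi,\pi]^2}\frac{\cos(p\cdot(x-y))-1}{P(p)}\,dp .
$$
Extend $G$ by averaging in each variable, and add $1/(4t)$ on the diagonal at centres. Then $\Delta G(\cdot,y)=\mathbf 1_y$ on $\mathbb U$. On $\mathbb Z^2$ we have the standard estimates $G(x,0)=O(\log(2+|x|))$ and
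$$
\nabla^\alpha G(x,0)=-\tfrac1{2\pi}\partial^\alpha\log|x|+O(|x|^{-|\alpha|-1}),\qquad |\alpha|\ge1, \tag{2.1}
$$
where $\nabla^\alpha$ is an iterated difference. They are uniform in $t$ because the $j$th derivatives of $1/P-|p|^{-2}$ are $O(|p|^{-j})$ near $0$, uniformly in $t$.

### 2.2. Harmonic polynomials and forms

Let $V$ be the space of finitely supported complex functions on the vertices of $\mathbb U$ with sum zero. We regard $f\in V$ as the functional $f(u)=\sum_xf(x)u(x)$. An example is the difference $\nabla_e$ along an edge $e$.

The *symbol* of a tensor in $V^{\otimes m}$ is its value on $e^{ip^1\cdot x}\otimes\dots\otimes e^{ip^m\cdot x}$, viewed as a formal power series. Elements of $V\otimes V$ are called *forms*, and their two variables are called $p$ and $q$.

Set $\tilde\omega_a=\omega_a(1-t\omega_a^2/8)^{-1/2}$ and
$$
A=\tfrac i2(\tilde\omega_1-i\tilde\omega_2),\qquad B=\tfrac i2(\tilde\omega_1+i\tilde\omega_2).
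$$
These series are odd. Their linear terms are the symbols of $\partial$ and $\bar\partial$, so they are formal coordinates. Moreover,
$$
P=-4(1-t\omega_1^2/8)(1-t\omega_2^2/8)\,AB .
$$

Polynomials in $x$ are dual to power series in $p$, and the harmonic polynomials are those that annihilate multiples of $AB$. They therefore have a basis $1,u_j,\bar u_j$ ($j\ge1$) dual to $1,A^j/j!,B^j/j!$. With $z=x_1+ix_2$, the polynomial $u_j$ is $z^j$ plus terms of lower degree with bounded coefficients.

A tensor has *order at least $j$* if it vanishes on every tensor product of harmonic polynomials of total degree less than $j$. Equivalently, write its symbol in the coordinates $A,B$ and discard multiples of each $A(p^l)B(p^l)$; then only terms of degree at least $j$ remain. Translations preserve this property.

**Lemma 2.1.** *Fix $j$. Let $u$ be harmonic in the interior of $\Lambda_r$, with $|u|\le1$. There is a harmonic polynomial $\Pi u$ of degree less than $j$, linear in $u$, whose coefficients on $u_m$ and $\bar u_m$ are $O(r^{-m})$, such that*
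$$
|u(x)-\Pi u(x)|\le C\big((1+|x|)/r\big)^j\qquad\text{on }\Lambda_{r/2}.
$$

*Proof.* Differences of harmonic functions on $\mathbb Z^2$ are harmonic. The discrete Caccioppoli and Sobolev inequalities therefore give $\nabla^\alpha u=O(r^{-|\alpha|})$ on $\Lambda_{3r/4}$. Hence the Newton polynomial of $u$ at $0$ of degree less than $j$ has the stated accuracy, and its coefficients of degree $m$ are $O(r^{-m})$.

Its Laplacian has degree at most $j-3$ and is $O(r^{-j})$ near $0$, so the Laplacian has coefficients $O(r^{-j})$. Subtract a polynomial of degree less than $j$ with the same Laplacian and with coefficients $O(r^{-j})$. ∎

Applying the lemma in each variable gives the following. If $\beta$ is a bounded tensor of order at least $j$, and $h$ is harmonic in each variable in the interior of $\Lambda_r$, then
$$
|\beta(h)|\le Cr^{-j}\sup|h|. \tag{2.2}
$$

### 2.3. Spanning trees

Let $\mathcal T$ be the weighted spanning tree of $\mathbb U$, and put $\xi_e=\mathbf 1\{e\in\mathcal T\}$. An *observable* is a function of finitely many $\xi_e$, and $\|\cdot\|$ is the supremum norm. We use the following facts; see [LP, Chapters 4 and 10].

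Since the network is recurrent, the free and wired limits agree, $\mathcal T$ is connected, and it can be sampled by Wilson's algorithm. Given the edges outside a finite set, $\mathcal T$ is a weighted choice among the completions to a spanning tree. By the transfer current theorem of Burton and Pemantle,
$$
\mathbb E\prod_{e\in E}\xi_e=\det\big(c_eG(\nabla_e,\nabla_f)\big)_{e,f\in E}. \tag{2.3}
$$
By the theorem of Feder and Mihail, the edges are negatively associated, and identifying two vertices decreases the tree stochastically.

The next lemma records two known consequences. The first uses a device of Newman, and the second follows [PP] and [AP].

**Lemma 2.2.** *(i) If $F,F'$ depend on disjoint edge sets $E,E'$, then*
$$
|\operatorname{Cov}(F,F')|\le C\|F\|\,\|F'\|\sum_{e\in E,\,f\in E'}c_ec_f\,G(\nabla_e,\nabla_f)^2 .
$$
*The sum is $O(|E||E'|\ell^{-4})$ if the sets are at distance $\ell\ge2$.*

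*(ii) If changing $\xi_e$ changes a real observable $F$ by at most $h_e$, then*
$$
\mathbb P(|F-\mathbb EF|>\lambda)\le2\exp\Big(-\lambda^2\big/8\textstyle\sum_eh_e^2\Big).
$$

*Proof.* (i) We may take $F,F'$ real and of norm at most $1$. Apply negative association to the increasing functions $2\sum_E\xi_e\pm F$ and $2\sum_{E'}\xi_f\pm F'$, and add the resulting inequalities in pairs. Then use (2.3) and (2.1).

(ii) Work in a finite subgraph and reveal the edges in decreasing order of $h_e$. By stochastic domination, the conditional laws for the two values of $\xi_e$ can be coupled so that the trees differ by exchanging $e$ with one unrevealed edge. The martingale increments are thus at most $2h_e$. Apply Azuma's inequality and pass to the limit. ∎

Let $e^1,e^2$ be the two sides of $[0,1]^2$ at the origin, and define
$$
S=\frac1t\Big(\sum_{\text{spokes }e\subset[0,1]^2}\xi_e-1\Big)-\frac{\xi_{e^1}+\xi_{e^2}}{1-t}.
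$$
Differentiating (2.3) with the resolvent identity gives, just as on a finite graph,
$$
\frac d{dt}\mathbb EF=\sum_{y\in\mathbb Z^2}\operatorname{Cov}(F,S_y). \tag{2.4}
$$

The bracket in $S$ is nonnegative with mean $O(t)$, and a side is present with probability $O(1-t)$. Hence $\mathbb E|S|\le C$. Use this in (2.4) for $y$ near $\Lambda_L$, and use Lemma 2.2(i) for the other $y$. The law $\mu_t$ of $\mathcal T\cap\Lambda_L$ then satisfies
$$
\|\mu_t-\mu_{t'}\|_{\rm TV}\le CL^2|t-t'|. \tag{2.5}
$$
By (2.3), the limit $\mu_0$ is the uniform spanning tree on $\mathbb Z^2$ with every centre attached as a leaf. The limit $\mu_1$ is the uniform spanning tree on $\frac{1+i}2\mathbb Z^2$.

The *contour* of a plane tree is the walk around it, which at each vertex takes the next edge in cyclic order. The uniform spanning tree on $\mathbb Z^2$ has one end, so its contour traverses each directed edge exactly once. The contour is within uniform distance $1$ of the Peano curve. For this tree,
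$$
\mathbb P(\text{the contour leaves }\Lambda_R\text{ between two visits to }\Lambda_m)\le C(m/R)^c. \tag{2.6}
$$
Indeed, by [BM, Theorem 1.1 and Lemma 2.1], outside an event of probability $C(m/R)^c$ all tree paths between points of $\Lambda_{m+1}$ stay in $\Lambda_{R-1}$. The same holds for the dual tree. An arc of the Peano curve is enclosed by the primal and dual paths joining its ends, and (2.6) follows.

### 2.4. Wick's formula

Take anticommuting symbols $\psi(f),\bar\psi(f)$, linear in $f\in V$. Identify the form $f\otimes g$ with $\psi(f)\bar\psi(g)$. For any kernel $\Theta$, define a linear functional by
$$
\Big\langle\prod_l\psi(f_l)\bar\psi(g_l)\Big\rangle_\Theta=\det\big(\Theta(f_l,g_m)\big)_{l,m}.
$$
Write an observable $O$ as a multilinear polynomial in the $\xi_e$, and replace $\xi_e$ by $c_e\psi(\nabla_e)\bar\psi(\nabla_e)$. This defines $\langle O\rangle_\Theta$, and (2.3) says that $\mathbb EO=\langle O\rangle_G$.

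Expanding determinants gives an element $O^\natural$ such that $\langle O\rangle_{G+H}=\langle O^\natural\rangle_H$ for all $H$. Its constant term is $\mathbb EO$.

Suppose that $O$ and $O'$ depend on disjoint sets of edges. Wick's formula states that $\langle OO'\rangle_{G+H}$ is obtained from the determinants for $O^\natural O'^\natural$ as follows: use $H$ in entries whose two arguments come from the same factor, and $G+H$ in the other entries. For two forms $\beta,\beta'$ the resulting expression is
$$
\beta(H)\beta'(H)-\sum\beta(x,y)\beta'(x',y')\,(G+H)(x,y')\,(G+H)(x',y). \tag{2.7}
$$

## 3. An estimate for conditional expectations

Let $\Sigma_R$ be the $\sigma$-algebra generated by the edges not in $\Lambda_R$ and by the partition of $\partial\Lambda_R$ into components of $\mathcal T\cap\Lambda_R$. It decreases as $R$ increases. Let $\mathcal H_r$ be the set of complex kernels on $\Lambda_r\times\Lambda_r$ that are bounded by $r^2$ and harmonic in each variable at interior vertices.

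**Proposition 3.1.** *For every $\alpha$ there is an $\alpha'$ such that, for all large $r$ and every observable $O$ supported in $\Lambda_{r/2}$,*
$$
\mathbb E\big|\mathbb E[O\mid\Sigma_{r^2}]\big|\le r^{-\alpha}\|O\|+r^{\alpha'}\sup_{H\in\mathcal H_r}|\langle O\rangle_{G+H}| .
$$

*Proof.* Let $\zeta$ be the set of edges of $\mathcal T$ not in $\Lambda_r$. Form a network $\mathcal N$ from $\Lambda_r$ by identifying boundary vertices that are connected in $\zeta\cap\Lambda_{r^2}$. Call a vertex of $\mathcal N$ a *node* if its component in $\zeta\cap\Lambda_{r^2}$ reaches $\partial\Lambda_{r^2}$. Number the nodes $1,\dots,m$ in their cyclic order on $\partial\Lambda_{r^2}$.

By Lemma A.1 there is $M=M(\alpha)$ with $\mathbb P(m>M)\le r^{-\alpha}$. It therefore suffices to bound $\mathbb E[FO\mid\zeta]$ when $m\le M$ and $F$ is $\Sigma_{r^2}$-measurable with $|F|\le1$. Constants may now depend on $M$.

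A *grove* is a spanning forest $\mathfrak f$ of $\mathcal N$ each of whose trees contains a node. Its weight $w(\mathfrak f)$ is the product of its conductances. It induces a partition $\pi(\mathfrak f)$ of the nodes, which is noncrossing by planarity. This partition determines whether $\mathfrak f$ completes $\zeta$ to a spanning tree, and it determines the value of $F$. Thus
$$
\mathbb E[FO\mid\zeta]=\mathcal Z_\zeta^{-1}\sum_{\mathfrak f}\phi(\pi(\mathfrak f))\,O(\mathfrak f)\,w(\mathfrak f),\qquad|\phi|\le1. \tag{3.1}
$$
Here $\mathcal Z_\zeta$ is the weighted number of spanning trees of $\mathcal N$ after the nodes connected in $\zeta$ are identified. Each identification multiplies this number by an effective resistance, which is at least $c/r$. So $\mathcal Z_\zeta\ge cr^{-M}\mathcal Z$, where $\mathcal Z$ is the weighted number of spanning trees of $\mathcal N$.

*Reduction to determinants.* Let $\pi$ be a noncrossing partition whose blocks have minima $x_1,\dots,x_l$ and maxima $y_1,\dots,y_l$. Put
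$$
\Delta_s=\Delta_{\mathcal N}+\sum_{k=1}^ls_k\mathbf 1_{x_k}\mathbf 1_{y_k}^{\sf T}.
$$
By the all-minors matrix-tree theorem [Ch], the coefficient of $s_1\cdots s_l$ in $\det\Delta_s$ is $\sum_{\mathfrak f}\varepsilon_\pi(\pi(\mathfrak f))w(\mathfrak f)$. Here $\varepsilon_\pi(\pi')=0$ unless every block of $\pi'$ contains exactly one of the $x_k$ and exactly one of the $y_k$. In that case $\varepsilon_\pi(\pi')$ is the sign of the resulting permutation.

Define the span of a partition to be the sum of $\max-\min$ over its blocks. If $\varepsilon_\pi(\pi')\ne0$, the span of $\pi'$ is at least $\sum_k(y_k-x_k)$, which is the span of $\pi$. Equality forces $\pi'$ to have the same sets of minima and maxima as $\pi$, and these sets determine a noncrossing partition. The matrix $(\varepsilon_\pi(\pi'))$ is therefore unitriangular.

It follows that $\phi$ is a combination of the $\varepsilon_\pi$ with bounded coefficients, and we may assume $\phi=\varepsilon_\pi$. Inserting distinct factors $\xi_e$ amounts to applying the operators $c_e\,\partial/\partial c_e$. Hence the sum in (3.1) is the coefficient of $s_1\cdots s_l$ in the polynomial
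$$
s\longmapsto\det\Delta_s\cdot\langle O\rangle_{\Delta_s^{-1}} . \tag{3.2}
$$
This polynomial is affine in each $s_k$. The coefficient is thus a difference quotient over $s_1\in\{1,2\}$ and $s_2,\dots,s_l\in\{0,\theta\}$, for any $\theta>0$.

*Bounds at these points.* First let $s_2=\dots=s_l=0$. Then $\det\Delta_s=s_1\mathcal Z$. The function $u=\Delta_s^{-1}\mathbf 1_y$ satisfies $u(y_1)=1/s_1$ and $\Delta_{\mathcal N}u=\mathbf 1_y-\mathbf 1_{x_1}$. Effective resistances between vertices other than centres are $O(r)$, uniformly in $t$. So the entries of $\Delta_s^{-1}$ between such vertices are $O(r)$.

Now take $\theta=c/r$ with $c$ small. A Neumann series shows that the same bound holds at all the points above, and that $|\det\Delta_s|\le C\mathcal Z$ there.

Pull $\Delta_s^{-1}$ back to $\Lambda_r$ and put $H=\Delta_s^{-1}-G$. This kernel is harmonic in each variable at interior vertices. It is $O(r)$ on $\mathbb Z^2\times\mathbb Z^2$, and hence everywhere by harmonicity at the centres. Thus $H\in\mathcal H_r$, and the coefficient in (3.2) is at most $Cr^{M}\mathcal Z\sup_H|\langle O\rangle_{G+H}|$. We may take $\alpha'=2M+1$. ∎

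## 4. A local identity for the change of lattice

Fix an integer $J\ge10$ and put $K=2J+20$. Constants may depend on $J$. We shall write $S$ as the sum of a product of two observables, a discrete divergence, and a remainder to which Proposition 3.1 applies.

### 4.1. Observables with a prescribed form

**Lemma 4.1.** *To each bounded symmetric form $\beta$ one can assign a bounded observable $[\beta]$, linearly in $\beta$, so that $[\beta]^\natural-\beta$ is the sum of a form and a $4$-tensor, both bounded and of order at least $K$. In particular, $[\beta]$ has mean zero.*

*Proof.* Choose two nonparallel edges: two sides if $t\le1/2$, and two spokes otherwise. For $a=1,2$, let $\nabla^a_x$ be the difference along the translate by $x$ of the $a$th edge. Let $\chi^a_x$ be $(\xi_e-\mathbb E\xi_e)/c_e$ for this translate.

The linear terms of the symbols of $\nabla^1_0$ and $\nabla^2_0$ are independent. Hence, modulo order $K$,
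$$
\beta=\sum_{a,b,x,y}\gamma_{ab}(x,y)\,(\nabla^a_x\otimes\nabla^b_y+\nabla^b_y\otimes\nabla^a_x)
$$
with $\gamma_{ab}$ bounded and linear in $\beta$. By (2.1), in complex notation,
$$
g_{ab}(x-y):=G(\nabla^a_x,\nabla^b_y)=\operatorname{Re}\frac{\lambda_{ab}}{(x-y)^2}+O(|x-y|^{-3}),\qquad\lambda_{ab}\ne0 .
$$

We seek bounded weights $w_{ab}(x,y)$, supported on $|x-y|\ge10$, such that
$$
\sum_{x,y}w_{ab}\,h=0,\qquad\sum_{x,y}w_{ab}\,g_{ab}\,h'=-\sum_{x,y}\gamma_{ab}\,h' . \tag{4.1}
$$
Here $h(x,y)$ ranges over all polynomials of degree at most $K$, and $h'$ over those that are harmonic in both variables.

Given such weights, let $[\beta]$ be $\sum w_{ab}(x,y)\chi^a_x\chi^b_y$ minus its mean. By (2.7), the form in $[\beta]^\natural$ is
$$
-\sum w_{ab}\,g_{ab}\,(\nabla^a_x\otimes\nabla^b_y+\nabla^b_y\otimes\nabla^a_x),
$$
and the $4$-tensor is $\sum w_{ab}\,\nabla^a_x\otimes\nabla^a_x\otimes\nabla^b_y\otimes\nabla^b_y$. So (4.1) gives the lemma.

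To solve (4.1), we show that $h+g_{ab}h'=0$ on $\{|x-y|\ge10\}$ implies $h=h'=0$. Suppose that $h'\ne0$, and let $h^*$ be its top homogeneous part, which is harmonic in the classical sense. Dilating $(x,y)$ shows that $\operatorname{Re}(\lambda_{ab}v^{-2})\,h^*$ is a polynomial, where $v=x-y$. Since $\lambda_{ab}\bar v^2+\bar\lambda_{ab}v^2$ is coprime to $v\bar v$, the polynomial $h^*$ is divisible by $v\bar v$. But for fixed $y$ it is the sum of a polynomial in $v$ and a polynomial in $\bar v$. Hence $h^*=0$, a contradiction.

Thus, for each $t$, the map $(h,h')\mapsto h+g_{ab}h'$ is injective after restriction to some finite set of pairs $(x,y)$, and (4.1) is solvable on that set. The map is continuous in $t$ on each of the closed intervals $[0,\frac12]$ and $[\frac12,1]$. Compactness gives a common finite set and uniform bounds. ∎

### 4.2. Cauchy integrals of the stress tensor

Write $A,B$ for the series in $p$ and $A',B'$ for those in $q$, and put $k=p+q$. Translation by $x$ multiplies the symbol of a form by $e^{ik\cdot x}$. Choose a bounded $f_j\in V$, supported on $\mathbb Z^2$, with symbol $A^j$ modulo degree $K$. For odd $j$ put
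$$
T_j=\tfrac12(f_1\otimes f_j+f_j\otimes f_1).
$$
The form $T=T_1$ is the stress tensor. Since $\psi(f_1)^2=\bar\psi(f_1)^2=0$,
$$
T\,T_j=0\quad\text{in the exterior algebra.} \tag{4.2}
$$

Let $\mathbb A$ be the finite-dimensional algebra of power series symmetric in $p$ and $q$, modulo terms of degree at least $K$. For $\gamma\in\mathbb A$, let $\gamma T$ denote a symmetric form on $\mathbb Z^2$ with symbol $\gamma AA'$ modulo degree $K$, chosen linearly and boundedly in $\gamma$.

By oddness, $\tilde\omega_a(p)+\tilde\omega_a(q)=k_aU_a$, where $U_a$ is symmetric with constant term $1$. Put $U=U_2/U_1$. Then $k_1+iUk_2$ is a multiple of $B+B'$. Since $(B+B')AA'$ lies in the ideal generated by $AB$ and $A'B'$,
$$
(k_1+iUk_2)\gamma T\quad\text{has order at least }K\text{ for every }\gamma\in\mathbb A. \tag{4.3}
$$

This is a Cauchy–Riemann equation for the operator $\mathcal D=\partial_1+iU\partial_2$, which acts on $\mathbb A$-valued functions on $\mathbb R^2$. A fundamental solution of $\mathcal D$ is
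$$
\Phi(x)=\frac1{2\pi(Ux_1+ix_2)} .
$$
For a real number $U>0$, this follows from the case $U=1$ by scaling. It follows in $\mathbb A$ by Taylor expansion in the nilpotent element $U-1$.

For a finitely supported function $\varphi:\mathbb Z^2\to\mathbb A$, define a form and an observable by
$$
\beta(\varphi)=\sum_x\tau_x(\varphi(x)T),\qquad X(\varphi)=\sum_x\tau_x[\varphi(x)T].
$$
Choose finitely supported $d_1,d_2$ with $\sum_yd_a(y)h(y)=\partial_ah(0)$ for all polynomials $h$ of degree at most $K$. Let
$$
\mathcal D^\sharp\varphi(x)=-\sum_y\big(d_1(y)+iUd_2(y)\big)\varphi(x-y).
$$
For smooth $\varphi$, the difference $\mathcal D^\sharp\varphi-\mathcal D\varphi$ is controlled by nearby derivatives of order $K+1$. Rearranging the sum gives
$$
X(\mathcal D^\sharp\varphi)=\sum_xO_x(\varphi(x)),\qquad O(\gamma):=-\sum_y\tau_y\big[(d_1(y)+iUd_2(y))\gamma T\big]. \tag{4.4}
$$
Without the square brackets, the last sum is a form with symbol $-i(k_1+iUk_2)\gamma AA'$ modulo degree $K$. By (4.3) this form has order at least $K$. By Lemma 4.1, so do all terms of $O(\gamma)^\natural$.

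Fix a smooth radial function $\sigma$ that vanishes on $|x|\le1$ and equals $1$ on $|x|\ge2$. Put $\sigma_\rho=\sigma(\cdot/\rho)$ and
$$
\kappa_\rho=\mathcal D(\sigma_\rho\Phi)=\rho^{-2}\kappa_1(\cdot/\rho).
$$
This function is smooth and supported on $\rho\le|x|\le2\rho$. For large $\rho$ and any $N\ge\rho$,
$$
\kappa_\rho-\kappa_N=\mathcal D^\sharp\Psi+\vartheta,\qquad\Psi=(\sigma_\rho-\sigma_N)\Phi,\qquad\sum_x|\vartheta(x)|\le C\rho^{-K}. \tag{4.5}
$$
Here $\Psi(x)=O(1/|x|)$ is supported on $\rho\le|x|\le2N$, and $\vartheta$ is supported on $\rho/2\le|x|\le3N$.

**Lemma 4.2.** *Let $j$ be odd with $j+3<J$. There is a bounded symmetric form $W_j$ which, modulo forms of order at least $j+4$, has symbol*
$$
\frac1{8\pi}\Big(\frac{AA'^{\,j+2}+A^{j+2}A'}{j+1}+\frac{A^jA'^{\,3}+A^3A'^{\,j}}2\Big), \tag{4.6}
$$
*and such that, for all large integers $\rho$ and all $H\in\mathcal H_{\rho^2}$,*
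$$
\big\langle X(\kappa_\rho)[T_j]\big\rangle_{G+H}=\mathbb E\big(X(\kappa_\rho)[T_j]\big)+W_j(H)+O(\rho^{8-J}).
$$

*Proof.* Write $\beta_\rho=\beta(\kappa_\rho)$. The sum of the absolute values of its coefficients is $O(1)$.

Apply Wick's formula. Each determinant has size at most $4$ and entries $O(\rho^4)$. It is harmonic in each vertex variable in a neighbourhood of radius $c\rho$. By (2.2), the error tensors of Lemma 4.1 contribute $O(\rho^{16-K})$.

What remains is (2.7) with $\beta=\beta_\rho$ and $\beta'=T_j$. The part independent of $H$ gives the expectation, as one sees by setting $H=0$. In the other parts we apply Lemma 2.1 in both variables. At a cost $O(\rho^{8-J})$, this replaces $H$ by a combination, with coefficients $O(\rho^4)$, of products $u\otimes w$ of basis polynomials of degree less than $J$.

*The part quadratic in $H$.* The form $\beta_\rho$ has symbol $\sum_x\kappa_\rho(x)e^{ik\cdot x}AA'$ modulo degree $K$. In $\mathbb A$, the exponential is a polynomial in $x$. Poisson summation therefore replaces the sum by an integral, with error $O(\rho^{-K})$. Since $\kappa_\rho$ is the Dirac mass at $0$ minus $\mathcal D((1-\sigma_\rho)\Phi)$,
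$$
\int\kappa_\rho e^{ik\cdot x}dx=1+i(k_1+iUk_2)\int(1-\sigma_\rho)\Phi\,e^{ik\cdot x}dx .
$$
By (4.3), $\beta_\rho(u\otimes w)=T(u\otimes w)+O(\rho^{-K})$. The quadratic part is thus $\langle TT_j\rangle_H+O(\rho^{8-K})$, and the first term vanishes by (4.2).

*The part linear in $H$.* Put $g_l=G(\cdot,f_l)$. On $u\otimes w$, the linear part of (2.7) is
$$
-\tfrac12\big(f_1(u)\beta_\rho(g_j\otimes w)+f_j(u)\beta_\rho(g_1\otimes w)\big)+(u\leftrightarrow w). \tag{4.7}
$$

Let $l\in\{1,j\}$. The function $g_l$ is harmonic outside a bounded set. For $\rho\le N\le2\rho$, (4.5), the version of (4.4) for forms, and (2.2) give
$$
(\beta_\rho-\beta_N)(g_l\otimes w)=O(\rho^{J+1-K}).
$$
So $\beta_\rho(g_l\otimes w)$ converges at this rate to a bounded limit $\ell_l(w)$. The limit vanishes on constants. On harmonic polynomials of degree less than $J$, it is therefore represented by a bounded element $\ell_l\in V$.

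To find its leading term, let $w$ have degree $m$ and top part $w^*$. By (2.1), $g_l$ is asymptotic to $(l-1)!/(4\pi z^l)$, together with its differences. The nonconstant terms of $\kappa_\rho(x)\in\mathbb A$ involve an additional difference, and so they gain a factor $\rho^{-1}$. If $\kappa^0$ is the constant term of $\kappa_1$, then $\int\kappa^0=1$ and
$$
\rho^{\,l+2-m}\beta_\rho(g_l\otimes w)\longrightarrow-\frac{l!}{4\pi}\int\kappa^0\,z^{-l-1}\,\partial w^*\,dx .
$$
Hence $\ell_l$ vanishes in degrees below $l+2$ and on $\bar u_{l+2}$, while $\ell_l(u_{l+2})=-(l+2)\,l!/(4\pi)$. Since $f_{l+2}(u_{l+2})=(l+2)!$,
$$
\ell_l=-\frac{f_{l+2}}{4\pi(l+1)}\quad\text{modulo order }l+3 .
$$

Define $W_j$ by (4.7), with $\ell_l(w)$ in place of $\beta_\rho(g_l\otimes w)$. This gives (4.6). The replacement costs $O(\rho^{J+5-K})$, and returning to the original $H$ in $W_j(H)$ costs $O(\rho^{4-2J})$. ∎

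### 4.3. The identity

**Proposition 4.3.** *There are bounded observables $Y,D^1,D^2$, with $\mathbb EY=0$ and $D^1,D^2$ real, such that for all large integers $\rho$ the observable*
$$
Z=S-\operatorname{Re}\big(X(\kappa_\rho)Y\big)-(\tau_{(1,0)}-1)D^1-(\tau_{(0,1)}-1)D^2
$$
*satisfies $|\langle Z-\mathbb EZ\rangle_{G+H}|\le C\rho^{8-J}$ for all $H\in\mathcal H_{\rho^2}$.*

*Proof.* We have $S^\natural=\mathbb ES+\dot\beta$, where
$$
\dot\beta=\sum_{\text{spokes }e\subset[0,1]^2}\nabla_e\otimes\nabla_e-\sum_{a=1,2}\nabla_{e^a}\otimes\nabla_{e^a}.
$$
On two linear functions, each of the two sums gives the scalar product of their gradients. So $\dot\beta$ has order at least $3$.

Write $\beta\approx0$ if, modulo order $J$, we have $\beta=(\tau_{(1,0)}-1)\beta^1+(\tau_{(0,1)}-1)\beta^2$ with bounded forms $\beta^1,\beta^2$. When $\beta$ is symmetric, the $\beta^a$ can be taken symmetric.

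The series $A+A'$ and $B+B'$ vanish when $q=-p$, so they lie in the ideal generated by $e^{ik_1}-1$ and $e^{ik_2}-1$. Multiplying the symbol of any form by either of them therefore gives a form $\approx0$.

Let $l,m\ge1$ with $l+m\ge3$. If $l\ge2$, then $A^lB'^{\,m}$ equals $(A+A')A^{l-1}B'^{\,m}$ modulo $A'B'$. If $m\ge2$, we use $B+B'$ in the same way. So all mixed monomials of degree at least $3$ are $\approx0$. Also,
$$
A^lA'^{\,m}\approx(-1)^{m-1}A^{l+m-1}A' .
$$
The symmetrization of $A^lA'^{\,m}$ is therefore $\approx0$ if $l+m$ is odd, and $\approx(-1)^{m-1}T_{l+m-1}$ if $l+m$ is even. The monomials in $B$ give the complex conjugate forms.

It follows that a bounded symmetric form of order at least $n\ge3$ is equivalent to a bounded combination of the $T_j$ and $\bar T_j$ with $j$ odd and $n\le j+1<J$. For $\dot\beta$, only $j\ge3$ occur. By (4.6),
$$
W_j\approx\frac1{4\pi}\Big(\frac1{j+1}+\frac12\Big)T_{j+2}+\big(\text{a combination of }T_l,\bar T_l\text{ with }l>j+2\big).
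$$
This system and its conjugate are triangular, with nonzero diagonal independent of $t$. Since $\dot\beta$ is real, we obtain $\dot\beta\approx\operatorname{Re}\sum_j\lambda_jW_j$ with bounded $\lambda_j$ and real symmetric $\beta^1,\beta^2$.

Take $Y=\sum_j\lambda_j[T_j]$ and $D^a=\operatorname{Re}[\beta^a]$. The claim follows from Lemmas 4.1 and 4.2 and from (2.2), since $\mathcal H_{\rho^2}$ is closed under conjugation. ∎

## 5. A continuity equation for the law of the tree

For an integer $\rho$, call $x+\Lambda_{\rho^4}$ the *block* at $x$, and let $\Sigma^x$ be the corresponding translate of $\Sigma_{\rho^4}$.

**Proposition 5.1.** *Fix $0<\epsilon'<1/100$ and an integer $\nu\ge1$. Let $L$ be large and $\rho=\lfloor L^{\epsilon'}\rfloor$. For each $t$ there are real functions $R_x$ of $\mathcal T$, $x\in\mathbb Z^2$, with*
$$
|R_x|\le C\rho,\qquad\mathbb E[R_x\mid\Sigma^x]=0,
$$
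*such that every real observable $F$ supported in $\Lambda_L$ with $\|F\|\le1$ satisfies*
$$
\Big|\,t(1-t)\frac d{dt}\mathbb EF-\sum_x\mathbb E[FR_x]\,\Big|\le CL^{-\nu-2}. \tag{5.1}
$$

Only blocks meeting $\Lambda_L$ contribute to the sum, since $F$ is $\Sigma^x$-measurable for all other $x$.

*Proof.* Put $N=L^{\nu+2}$. We choose $J$ at the end, depending only on $\epsilon'$ and $\nu$.

Substitute Proposition 4.3 and (4.5) into (2.4). All sums converge absolutely by Lemma 2.2(i), and the terms $D^a$ telescope. Using (4.4), we obtain
$$
\begin{aligned}
\frac d{dt}\mathbb EF={}&\sum_x\operatorname{Cov}\big(F,\,Z_x+\operatorname{Re}O_x(v_x)\big)\\
&+\operatorname{Re}\sum_y\operatorname{Cov}\big(F,\tau_y(X(\vartheta)Y)\big)+\operatorname{Re}\sum_y\operatorname{Cov}\big(F,\tau_y(X(\kappa_N)Y)\big),
\end{aligned} \tag{5.2}
$$
where
$$
v_x=\sum_y\Psi(x-y)\,Y_y\in\mathbb A .
$$

*The second sum.* The observable $X(\vartheta)Y$ has norm $O(\rho^{-K})$ and support of radius $O(N)$. Use the trivial bound for $|y|\le10N$ and Lemma 2.2(i) beyond. The sum is $O(N^2\rho^{-K})$, which is $O(1/N)$ if $J$ is large.

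*The third sum.* Its $y$th term is a sum of $O(N^2)$ covariances $\mathbb E[(F-\mathbb EF)X'Y_y]$. Here $X'$ has mean zero and norm $O(N^{-2})$, and it is located at a point $y'$ with $N\le|y-y'|\le2N$.

If $|y|\ge10N$, Lemma 2.2(i) bounds this covariance by $CN^{-2}L^2|y|^{-4}$. Otherwise, one of $y,y'$ is at distance at least $N/2$ from the origin. The corresponding factor has mean zero and is at distance at least $cN$ from both other factors. Lemma 2.2(i) then gives $CN^{-2}L^2N^{-4}$. The whole sum is therefore $O(L^2N^{-2})=O(1/N)$.

*The first sum.* After multiplication by $t(1-t)$, its observables have norm $O(N)$ and supports of radius $O(N)$. By Lemma 2.2(i), the terms with $|x|>N^4$ contribute $O(1/N)$.

The variable $v_x$ has mean zero. Changing an edge at distance $\ell$ from $x$ changes it by $O(1/(1+\ell))$, and the squares of these changes sum to $O(\log N)$. By Lemma 2.2(ii),
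$$
\mathbb P(|v_x|>\rho)\le C\exp(-c\rho^2/\log N).
$$
At a further total cost $O(1/N)$, we may therefore replace the remaining observables by
$$
Q_x=t(1-t)\Big(Z_x-\mathbb EZ+\operatorname{Re}O_x\big(v_x\mathbf 1\{|v_x|\le\rho\}\big)\Big),\qquad|Q_x|\le C\rho .
$$

We now apply Proposition 3.1 twice. With $r=\rho^2$, Proposition 4.3 gives
$$
t(1-t)\,\mathbb E\big|\mathbb E[Z_x-\mathbb EZ\mid\Sigma^x]\big|\le C\rho^{-2\alpha}+C\rho^{2\alpha'+8-J}.
$$
Next take $r=\lfloor\sqrt\rho/2\rfloor$. Since $\Psi$ vanishes within distance $\rho$ of the origin, $v_x$ is measurable with respect to the translate by $x$ of $\Sigma_{r^2}$. This $\sigma$-algebra contains $\Sigma^x$. The observable $O(\gamma)$ is linear in $\gamma$, and all terms of $O(\gamma)^\natural$ have order at least $K$. Hence (2.2) gives
$$
\mathbb E\big|\mathbb E[O_x(v_x\mathbf 1\{|v_x|\le\rho\})\mid\Sigma^x]\big|\le C\rho\,\big(r^{-\alpha}+r^{\alpha'+4-K}\big).
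$$

Choose $\alpha$ large, which fixes $\alpha'$, and then choose $J$ large. We obtain $\mathbb E|\mathbb E[Q_x\mid\Sigma^x]|\le N^{-10}$ for large $L$.

Put $R_x=Q_x-\mathbb E[Q_x\mid\Sigma^x]$. Then $\operatorname{Cov}(F,Q_x)=\mathbb E[FR_x]+O(N^{-10})$. Summing over the $O(N^8)$ remaining values of $x$ proves (5.1). ∎

All the choices in Sections 4 and 5 can be made measurably in $t$, for instance by taking solutions of least norm in each linear system.

## 6. Local resampling and proof of Theorem 1.1

By the *distance* between two embedded trees we mean the sum of the $d$-distance of their Peano curves and the $d_{\mathcal H}$-distance of their sets of triples.

**Proposition 6.1.** *Let $\epsilon,\nu>0$. For all large real $n$, the uniform spanning trees $\mathcal T^0$ on $\mathbb Z^2$ and $\mathcal T^1$ on $\frac{1+i}2\mathbb Z^2$ can be coupled so that, with probability at least $1-n^{-\nu}$, the distance between $n^{-1}\mathcal T^0$ and $n^{-1}\mathcal T^1$ is at most $n^{-1+\epsilon}$.*

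*Proof.* We may assume that $\epsilon<1$ and that $\nu$ is an integer. Put $m=\lceil n^2\rceil$. By (2.6), we can take $L$ to be a fixed large power of $m$ so that, with probability $1-O(n^{-\nu-1})$,
$$
\text{the contour of }\mathcal T^0\text{ stays in }\Lambda_{L/2}\text{ between any two visits to }\Lambda_{3m}. \tag{6.1}
$$
Choose $\epsilon'$ so small that $\rho=\lfloor L^{\epsilon'}\rfloor\le n^{\epsilon/20}$, and apply Proposition 5.1.

*The Markov chain.* For each block meeting $\Lambda_L$, let $\mathcal T$ and $\mathcal T'$ be two samples of the tree that agree on $\Sigma^x$ and are conditionally independent given it. For configurations $\zeta,\zeta'$ in $\Lambda_L$, define
$$
j_x(\zeta,\zeta')=\mathbb E\left[\mathbf 1\{\mathcal T\cap\Lambda_L=\zeta,\ \mathcal T'\cap\Lambda_L=\zeta'\}\,\frac{R_x^-(\mathcal T)\,R_x^+(\mathcal T')}{\mathbb E[R_x^+\mid\Sigma^x]}\right],
$$
with $0/0=0$. The positive and negative parts of $R_x$ have the same conditional mean. Therefore
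$$
\sum_{\zeta'}j_x(\zeta,\zeta')\le C\rho\,\mu_t(\zeta),\qquad\sum_{\zeta,\zeta'}j_x(\zeta,\zeta')\big(F(\zeta')-F(\zeta)\big)=\mathbb E[FR_x].
$$

Use the time $s=\log(t/(1-t))$, so that $d/ds=t(1-t)\,d/dt$. Let $t_0=L^{-\nu-4}$. Start from $\mu_{t_0}$ and run, until $t=1-t_0$, the finite-state chain that jumps from $\zeta$ to $\zeta'$ in the block at $x$ with rate $j_x(\zeta,\zeta')/\mu_t(\zeta)$. The total time is $O(\log L)$.

By (5.1), $\mu_t$ solves the forward equation of this chain up to an error of total mass $O(L^{-\nu-2})$ per unit time. Markov evolution contracts total variation, so the final law is within $O(L^{-\nu-1})$ of $\mu_{1-t_0}$.

By (2.5), we can now couple the chain with both trees. Outside an event of probability $O(L^{-\nu-1})$, it starts from $\mathcal T^0\cap\Lambda_L$ with leaves attached, and it ends at $\mathcal T^1\cap\Lambda_L$.

*The range of the jumps.* The jumps in each block can be taken from a Poisson clock of rate $C\rho$, with independent clocks for different blocks. A *relay* is a sequence of jumps at increasing times in which consecutive blocks intersect. The expected number of relays of length $l$ is at most
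$$
CL^2\,(C\rho^9\log L)^l/l!\,.
$$
For $l=\rho^{10}$ this is smaller than every power of $1/L$. We may thus assume that every relay spans a distance at most $D=3\rho^{14}=o(n^\epsilon)$.

*The effect of one jump.* The configurations before and after a jump are restrictions of two spanning trees. These trees have the same edges outside the block and the same connections inside it.

Given a path in the old tree, keep its outside edges. Replace each passage through the block by the new inside path with the same endpoints. If the path begins or ends with inside edges, collapse that portion to a vertex. The result is a walk without backtracking, and hence a path in the new tree.

A finite arc of the contour is treated in the same way. When the contour enters the block by an outside edge, it leaves by the next outside edge, in cyclic order around the block, that is attached to the same inside component. This edge is the same for both trees. So the result is an arc of the new contour.

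In both cases, the old and new walks have a monotone matching in which matched vertices either coincide or both lie in the block. When these matchings are composed, each vertex moves along a relay. A path or arc in $\Lambda_{3L/4}$ therefore ends within Euclidean uniform distance $D+1$ of where it began. In particular, it never meets a block that touches $\partial\Lambda_L$, so the construction depends only on the states of the chain. The same argument applies with the jumps reversed.

*The Peano curves.* Call a vertex *marked* if it lies outside $\Lambda_{2m}$. Whenever a jump occurs in a block containing a marked vertex, mark the whole block. Since $D<m$, no vertex of $\Lambda_m$ is ever marked.

By (6.1), the initial contour has an arc in $\Lambda_{L/2+1}$ with the following property: its ends are marked, and it traverses every directed tree edge that has an unmarked endpoint. Each jump preserves this property.

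- If the block contains a marked vertex, all its vertices become marked, and the outside edges of the arc are unchanged.
- If it does not, the arc contains every entrance to the block and the whole passage that follows it. The new arc then contains every directed inside edge of the new tree.

Consequently the final arc contains all visits of the contour of $\mathcal T^1$ to $\Lambda_m$. The remaining parts of both contours lie outside $\Lambda_m$. After scaling by $1/n$, they are within chordal distance $O(1/n)$ of $\infty$. The Peano curves are thus at distance $O(D/n)$.

*The branches.* Take a path of either tree that meets $\Lambda_m$. Its part between the first and last visits to $\Lambda_m$ is covered by the contour arc just considered, so this part lies in $\Lambda_{3L/4}$. It is therefore within $D+2$ of a path of the other tree.

After scaling, the rest of the path is within $O(1/n)$ of $\infty$. So is any path that misses $\Lambda_m$. The $d_{\mathcal H}$-distance is therefore $O(D/n)$ as well. ∎

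*Proof of Theorem 1.1.* Let $\mathcal T^{(l)}$ be the uniform spanning tree on $(\frac{1+i}2)^l\delta\mathbb Z^2$, and put $n_l=2^{l/2}/\delta$. Rotations preserve the chordal metric. So Proposition 6.1, with parameters $\epsilon/2$ and $\nu+1$, couples $\mathcal T^{(l)}$ with $\mathcal T^{(l+1)}$ for every $l\ge0$. We may assume $\epsilon<1$.

Glue these couplings together. By the Borel–Cantelli lemma, the Peano curves and the sets of triples are almost surely Cauchy sequences, and so they converge. Outside an event of probability $\sum_ln_l^{-\nu-1}\le\delta^\nu$, the distance from $\mathcal T^{(0)}$ to the limit is at most
$$
\sum_ln_l^{-1+\epsilon/2}\le\delta^{1-\epsilon}.
$$

For even $l$, the lattice is $2^{-l/2}\delta\mathbb Z^2$. Hence the limiting set of triples has the law of $\mathfrak T$. By (2.6), the first and last times at which the area-parametrized Peano curves visit a given ball are tight. Their locally uniform convergence in law therefore implies convergence in law for $d$. The limiting curve is thus SLE$_8$.

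Finally, $\eta$ passes through the origin, while $\eta_\delta$ stays at Euclidean distance at least $\delta/4$ from it. This gives the lower bound. The statement about the Prokhorov distance follows by taking $\nu=1$. ∎

## 7. Remarks on the method and the optimality of the rate

The only loss in the argument is the power of $\rho$ that bounds the range of a relay. Since $\rho$ can be an arbitrarily small power of $n$, this does not affect the exponent. Such a choice is possible for three reasons.

First, the networks all have the same effective conductivity, so $\dot\beta$ has order at least $3$. The forms $W_j$ account for every such perturbation, to any prescribed order.

Second, the loss $r^{\alpha'}$ in Proposition 3.1 does not depend on that order. We can therefore choose $J$ last.

Third, the amplitude $v_x$ is the Cauchy transform of a centred local field. Its variance grows only logarithmically with the cutoff $N$. Each move of the chain is local, although its rate depends on the tree on all scales.

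The lower bound comes from the resolution of the lattice alone. The theorem says that, up to a factor $\delta^{o(1)}$, nothing else limits the approximation. We have not quantified this factor. We have also not treated domains with boundary, where Section 4 would need a boundary version, or the capacity and area parametrizations.

## Appendix A. An estimate for annulus crossings

For the square lattice, estimates of the following kind are proved in [ABNW]. We need a version that is uniform in $t$.

**Lemma A.1.** *For every $\alpha$ there is an $M$ such that the following holds for all large $r$. With probability at least $1-r^{-\alpha}$, the edges of $\mathcal T$ that lie in $\Lambda_{r^2}$ but not in $\Lambda_r$ form fewer than $M$ components meeting both $\partial\Lambda_r$ and $\partial\Lambda_{r^2}$.*

*Proof.* Suppose there are $M$ such components. In each, choose a crossing $\gamma_j$ that meets the boundary of the annulus only at its ends. Label the crossings cyclically. Choose $y_j\in\gamma_j$ on $\partial\Lambda_m$, where $m=\lfloor r^{3/2}\rfloor$.

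Let $\Omega_j$ be the set of points of $\mathbb Z^2$ in the annulus strictly between $\gamma_{j-1}$ and $\gamma_{j+1}$, on the side containing $\gamma_j$. Each point lies in at most two of these sets.

Consider the shells $\{s/2\le|x|_\infty\le2s\}$, where $s$ is a power of $4$. By averaging, there is a $j$ with the following property. On each side of $\partial\Lambda_m$, at least $c\log r$ shells of the annulus contain at most $Cs^2/M$ points of $\Omega_j$.

The random walk on $\mathbb U$, observed on $\mathbb Z^2$, is symmetric and has bounded steps. Its $l$-step transition probabilities are at most $C/l$, uniformly in $t$. Start it on $\partial\Lambda_s$ in one of the shells just found, and take $l=\lceil s^2M^{-1/2}\rceil$. To leave the shell before leaving $\Omega_j$, it must either leave the shell within $l$ steps, or be in both the shell and $\Omega_j$ at time $l$. This has probability at most
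$$
\frac{Cl}{s^2}+\frac{Cs^2}{Ml}\le CM^{-1/2}.
$$
By the strong Markov property, the walk from $y_j$ reaches the boundary of the annulus before hitting $\gamma_{j-1}\cup\gamma_{j+1}$ with probability at most
$$
2(CM^{-1/2})^{c\log r}\le r^{-\alpha-21}, \tag{A.1}
$$
provided $M$ is large.

Now fix the four endpoints of two crossings and a vertex $y$. There are $O(r^{20})$ choices. Condition on the two tree paths $\gamma,\gamma'$ joining these endpoints, and suppose that the escape probability from $y$ satisfies (A.1).

The rest of $\mathcal T$ is the spanning tree of the network in which $\gamma$ and $\gamma'$ are each contracted. It stochastically dominates the spanning tree of the network in which $\gamma\cup\gamma'$ is contracted to one vertex. In the latter, Wilson's algorithm joins $y$ to $\gamma\cup\gamma'$ inside the annulus with probability at least $1-r^{-\alpha-21}$. This event is increasing, so the same bound holds for $\mathcal T$.

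But $y_j$ is not joined to $\gamma_{j-1}\cup\gamma_{j+1}$ inside the annulus. A union bound over the choices completes the proof. ∎

## References

[ABNW] M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson, Scaling limits for minimal and random spanning trees in two dimensions, *Random Structures Algorithms* 15 (1999).

[AP] R. Adamczak and B. Polaczyk, Concentration inequalities for some negatively dependent binary random variables, *ALEA* 20 (2023).

[AR] D. Adame-Carrillo and W. M. Ruszel, The fermionic DGFF and its scaling limit logCFT, arXiv:2508.03972.

[BJK] C. Beneš, F. Johansson Viklund and M. J. Kozdron, On the rate of convergence of loop-erased random walk to SLE₂, *Comm. Math. Phys.* 318 (2013).

[BM] M. T. Barlow and R. Masson, Spectral dimension and random walks on the two dimensional uniform spanning tree, *Comm. Math. Phys.* 305 (2011); arXiv:0912.4765.

[BR] I. Binder and L. Richards, Power rate of convergence of discrete curves: framework and applications, arXiv:2407.10243.

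[Ca] J. Cardy, Operator content of two-dimensional conformally invariant theories, *Nuclear Phys. B* 270 (1986).

[CCRR] L. Chiarini, A. Cipriani, A. Rapoport and W. Ruszel, Fermionic Gaussian free field structure in the Abelian sandpile model and uniform spanning tree, arXiv:2309.08349.

[Ch] S. Chaiken, A combinatorial proof of the all minors matrix tree theorem, *SIAM J. Algebraic Discrete Methods* 3 (1982).

[DKKMO] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and M. Oulamara, Rotational invariance in critical planar lattice models, arXiv:2012.11672.

[HKV] C. Hongler, K. Kytölä and F. Viklund, Conformal field theory at the lattice level: discrete complex analysis and Virasoro structure, *Comm. Math. Phys.* 395 (2022).

[HS] N. Holden and X. Sun, SLE as a mating of trees in Euclidean geometry, *Comm. Math. Phys.* 364 (2018); arXiv:1610.05272.

[JV] F. Johansson Viklund, Convergence rates for loop-erased random walk and other Loewner curves, *Ann. Probab.* 43 (2015).

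[Ka] H. G. Kausch, Symplectic fermions, *Nuclear Phys. B* 583 (2000).

[KMT] J. Komlós, P. Major and G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. II, *Z. Wahrsch. Verw. Gebiete* 34 (1976).

[Ko] G. Kozma, The scaling limit of loop-erased random walk in three dimensions, *Acta Math.* 199 (2007).

[KW] R. W. Kenyon and D. B. Wilson, Boundary partitions in trees and dimers, *Trans. Amer. Math. Soc.* 363 (2011).

[LMZ] S.-Y. Lan, J. Ma and W. Zhou, The rate of convergence of harmonic explorer to SLE₄, arXiv:2003.01949.

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[LSW] G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, *Ann. Probab.* 32 (2004).

[PP] R. Pemantle and Y. Peres, Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures, *Combin. Probab. Comput.* 23 (2014).

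[S1] O. Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, *Israel J. Math.* 118 (2000).

[S2] O. Schramm, Conformally invariant scaling limits: an overview and a collection of problems, *Proceedings of the ICM 2006*, Vol. I.
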